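\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\jp}[1]{\langle#1\rangle}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Zu}{Z_{\mathrm u}}
\newcommand{\Zs}{Z_{\mathrm s}}

\title[Self-similar blow-up for HW]{Stable self-similar blow-up for the slightly mass-supercritical half-wave equation}
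\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper concerns singularity formation for the focusing half-wave equation on the line,
\[
i\partial_tu=|D|u-|u|^{p-1}u,
\]
with $p$ slightly above the mass-critical exponent $3$. We construct an exact self-similar blow-up profile which bifurcates from the ground state. Its collapse speed $b$ is tied to the critical Sobolev exponent $s_c$ by
\[
s_c=(K+o(1))\,b^{-1}e^{-2\pi/b}\quad\text{as}\quad p\downarrow3,\qquad K>0.
\]
We deduce that smooth compactly supported data can blow up in finite time, and that self-similar blow-up occurs for an open set of even data in $H^1$.

The starting point is the almost self-similar profile with exponentially small error that Kim, Kwon, and Park built in $\Lambda$-analytic spaces for $p=3$. We correct it to an exact profile at the price of one Lagrange multiplier, and we compute this multiplier beyond all orders in $b$. The main difficulty is to show that it does not vanish. For the stability, we use a spectral property proved by Park.
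\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
The subject of this paper is the \emph{mass-supercritical focusing half-wave equation} in one dimension,
\begin{equation}\label{eq:HW}
\begin{cases}
i\partial_tu=|D|u-|u|^{p-1}u,\qquad (t,x)\in\R\times\R,\\
u(0,x)=u_0(x),
\end{cases}
\end{equation}
where $p>3$ and $\widehat{|D|u}=|\xi|\widehat u$. It is a basic model for a focusing nonlinearity competing with a nonlocal, non-dispersive linear flow. To our knowledge, it has been open whether any solution of \eqref{eq:HW} blows up in finite time, for any $p>3$. We answer this question for $p$ close to $3$, and we show that the blow-up we find is self-similar and stable under even perturbations.

Equation \eqref{eq:HW} is preserved by translations, by phase rotations, and by the scaling $u\mapsto\lambda^{\frac1{p-1}}u(\lambda t,\lambda x)$. It conserves the mass and the energy,
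\[
M(u)=\int_\R|u|^2dx,\qquad E(u)=\frac12\int_\R||D|^{1/2}u|^2dx-\frac1{p+1}\int_\R|u|^{p+1}dx,
\]
and it is locally well-posed in $H^1$. The scaling leaves $\dot H^{s_c}$ invariant, where
\[
s_c\coloneqq\frac12-\frac1{p-1}.
\]
Thus $p=3$ is the mass-critical exponent. Throughout, $Q$ is the ground state for $p=3$, that is, the even positive Gagliardo--Nirenberg optimizer solving
\[
|D|Q+Q-Q^3=0.
\]
Its uniqueness and nondegeneracy are due to Frank and Lenzmann \cite{FL}.

Let us review what is known. For $p=3$, blow-up solutions were constructed at the minimal mass by Krieger, Lenzmann, and Rapha\"el \cite{KLR}, and slightly above it in \cite{KKP25}. Park \cite{Park} proved that even negative-energy solutions with mass close to $M(Q)$ blow up, and Kim, Kwon, and Park \cite{KKP} obtained the log-log upper bound on their rate. For the dispersion $(-\Delta)^s$ with $\frac12<s<1$ and radial data in dimensions $d\geq2$, localized virial identities give finite-time blow-up. This was shown by Boulenger, Himmelsbach, and Lenzmann \cite{BHL} for a range of supercritical powers, and recently by Nguyen and Dinh \cite{ND} for the critical power. Both works exclude $s=\frac12$ and $d=1$. For the supercritical half-wave equation with radial data and $d\geq2$, Bellazzini, Georgiev, and Visciglia \cite{BGV} obtained the alternative between finite-time blow-up and exponential growth. In their numerical study, Klein, Sparber, and Markowich \cite[Section~3.1]{KSM} expect supercritical blow-up for fractional Schr\"odinger equations to be self-similar, and they point out that the existence of a profile is unknown.

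For $b>0$ and $\lambda(t)=b(T-t)$, the function $\lambda^{-\frac1{p-1}-\frac ib}P(x/\lambda)$ solves \eqref{eq:HW} exactly when
\begin{equation}\label{eq:profile}
|D|P+P-ib\Big(\frac1{p-1}+y\partial_y\Big)P=|P|^{p-1}P.
\end{equation}
Our first theorem solves this equation.

\begin{theorem}[Self-similar profile]\label{thm:profile}
There is $p^*>3$ such that, for every $p\in(3,p^*)$, equation \eqref{eq:profile} has a nonzero even solution $P\in\dot H^{1/4}\cap\dot H^2$ for some $b=b(p)>0$. As $p\downarrow3$, one has $b\to0$, $P\to Q$ in $\dot H^{1/4}\cap\dot H^2$, and
\begin{equation}\label{eq:law}
s_c=\Big(\frac{\kappa^2}{M(Q)}+o(1)\Big)\frac1b\,e^{-\frac{2\pi}b}.
\end{equation}
Here $\kappa$ is defined as follows. The restriction of $Q$ to $(0,\infty)$ has a holomorphic extension $q$ to the first quadrant, and
\begin{equation}\label{eq:kappa}
\kappa\coloneqq-2\lim_{t\to\infty}e^t\Im q(0^++it)\in(0,\infty).
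\end{equation}
\end{theorem}

The profile has infinite mass, since otherwise pairing \eqref{eq:profile} with $iP$ would give $bs_cM(P)=0$. It nevertheless describes the blow-up of solutions with finite mass.

\begin{theorem}[Finite-time blow-up and stability]\label{thm:blowup}
If $p^*$ is close enough to $3$, then for each $p\in(3,p^*)$ there are $\alpha,\delta>0$ with the following properties.
\begin{enumerate}
\item There is an even $u_0\in C_c^\infty(\R)$ whose solution $u\in C([0,T);H^1)$ blows up at a finite time $T$, with
\begin{equation}\label{eq:blowup}
u(t,x)=\frac{e^{i\gamma}}{\lambda(t)^{\frac1{p-1}+\frac ib}}(P+\epsilon(t))\Big(\frac x{\lambda(t)}\Big),\qquad
\norm{\epsilon(t)}_{\dot H^{1/4}\cap\dot H^1}\lesssim_p(T-t)^\alpha,
\end{equation}
where $\lambda(t)=b(T-t)$ and $\gamma\in\R$. In particular, $\norm{u(t)}_{\dot H^{1/2}}\sim_p(T-t)^{-\frac1{p-1}}$.
\item The same conclusion holds for every even $u_0\in H^1$ with $\norm{u_0-P}_{\dot H^{1/4}\cap\dot H^1}<\delta$. These data form a nonempty open set of even functions in $H^1$.
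\end{enumerate}
\end{theorem}

\begin{remark}[Method and novelties]
The key idea comes from \cite{KKP}. That work solves the self-similar equation for $p=3$ up to an error $e^{-c/b}$. It measures regularity with the scaling generator $\Lambda$, carries the expansion in $b$ to order $1/b$, and uses the mass identity to remove the solvability obstruction. There, the error is a term to be discarded. Here, we isolate the part of it that cannot be removed. This part is a flux of mass towards infinity, and it balances the supercriticality $s_c$. The new steps are the computation of this flux, the proof that $\kappa\neq0$, and a Lyapunov functional for the linearized flow.

Several other ideas are borrowed. Exponentially small terms are detected in the complex plane in the spirit of Kruskal and Segur \cite{KS}. Continuing the solution of a nonlinear boundary problem through a complex ODE goes back to Lewy \cite{Lewy}; Amick and Toland \cite{AT} used a complex ODE for the Benjamin--Ono soliton. The iteration in Section~\ref{sec:tail} is of the type used by Neishtadt \cite{Nei}.
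\end{remark}

\begin{remark}[Comparison to NLS]
For the slightly supercritical nonlinear Schr\"odinger equation, Merle, Rapha\"el, and Szeftel \cite{MRS} found an open set of data blowing up at the self-similar rate. Exact profiles were constructed by Bahri, Martel, and Rapha\"el \cite{BMR}, with a law like \eqref{eq:law} in which $\pi$ replaces $2\pi$. Their asymptotic stability was proved by Li \cite{Li1,Li2}, and we follow the same division into finite-codimensional stability and mode stability. The profiles of \cite{BMR} are obtained by matching solutions of a radial ODE, and the linear theory of \cite{Li1} uses Strichartz estimates. Neither tool exists for \eqref{eq:HW}. Moreover, the NLS counterpart of $\kappa$ is the leading coefficient of the ground state at infinity, which is known to be positive. Here the ground state decays algebraically, and $\kappa$ lies beyond all orders of its expansion at infinity.
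\end{remark}

\subsection{Strategy of the proof}
Let $\Lambda=\frac12+y\partial_y$. For small $b$ and $|\nu|\ll b$, we solve
\begin{equation}\label{eq:intro mu}
|D|P+(1+\nu+i\mu)P-ib\Lambda P=|P|^{p-1}P
\end{equation}
for the two unknowns $P$ and $\mu\in\R$. After a rescaling, this is \eqref{eq:profile} when $\mu=bs_c$. The resolvent of $|D|+1-ib\Lambda$ loses a factor $b^{-1}$, which is harmless if we start from an almost self-similar profile $Q_b$ with error $e^{-c/b}$. We obtain $P=Q_b+O(e^{-c/b})$. The same smallness shows that $\mu$ depends so weakly on $p$ that it suffices to compute it for $p=3$.

For $p=3$, equation \eqref{eq:intro mu} can be read as a first-order ODE whose source is holomorphic in the upper half-plane. We continue $P$ from the positive and from the negative half-line up to the imaginary axis. The jump between the two continuations solves a homogeneous linear ODE. This ODE connects the jump of $Q$, which is measured by $\kappa$, to the coefficient of the non-$L^2$ tail of $P$. The balance of mass then gives
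\[
\mu=\Big(\frac{\kappa^2}{M(Q)}+o(1)\Big)e^{-\frac{2\pi(1+\nu)}b}.
\]
A sign argument based on the monotonicity of $Q$ shows that $\kappa>0$, so $\mu=bs_c$ can be solved.

In self-similar variables, the flow linearized at $P$ has only finitely many non-decaying modes. This gives Theorem~\ref{thm:blowup}\,(1). For part (2), we show that all these modes come from symmetries. One mode is damped at an exponentially small rate, because $\partial_\nu\mu<0$. The others are controlled by the local-virial form
\[
\mathbf H(\epsilon)\coloneqq\norm{\epsilon}_{\dot H^{1/2}}^2+\int_\R yQQ'\big(6(\Re\epsilon)^2+2(\Im\epsilon)^2\big)dy.
\]
Write $(f,g)_r=\Re\int f\bar g$ and $\norm{f}_{\cH^{1/2}}^2=\norm f_{\dot H^{1/2}}^2+\norm{\jp y^{-2}f}_{L^2}^2$.

\begin{proposition}[Spectral property, {\cite[Theorem 1.2]{Park}}]\label{prop:spectral}
There are $c,C>0$ such that every even $\epsilon\in H^{1/2}$ satisfies
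\[
\mathbf H(\epsilon)\geq c\norm\epsilon_{\cH^{1/2}}^2-C\big((\epsilon,Q)_r^2+(\epsilon,\Lambda Q)_r^2+(\epsilon,i\Lambda Q)_r^2+(\epsilon,i\Lambda^2Q)_r^2\big).
\]
\end{proposition}

\begin{remark}[Scope]
The proof of Proposition~\ref{prop:spectral} in \cite{Park} is computer-assisted. We use it only for Theorem~\ref{thm:blowup}\,(2). Theorem~\ref{thm:profile} and Theorem~\ref{thm:blowup}\,(1) do not depend on it. We do not treat odd perturbations, or exponents far from $3$.
\end{remark}

\section{Notation and preliminaries}
\underline{\textit{Notations.}}
We write $\widehat f(\xi)=\int f(y)e^{-iy\xi}dy$ and
\[
f_p(z)=|z|^{p-1}z,\qquad\Lambda_p=\Lambda-s_c,\qquad G_0=(|D|+1)^{-1},\qquad\omega=1+\nu.
\]
Note that $[|D|,\Lambda]=|D|$. Implicit constants do not depend on $b,\nu,p$ unless a subscript says so. The symbol $\Gamma_b$ stands for a quantity $Ce^{-c/b}$, where $C,c>0$ may change from line to line. In particular, it absorbs negative powers of $b$.

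For $k\in\{\frac12,1,2\}$, let $Z^k$ be the Hilbert space of even functions in $\dot H^{1/4}\cap\dot H^k$, realized as a subspace of $L^4$. We set $Z=Z^1$. Even test functions are dense in $Z^k$, and $\norm{\widehat h}_{L^1}\lesssim\norm h_Z$.

We will need complex values of $\nu$, so we complexify. A \emph{pair} is a function $U=(U_+,U_-)$ with values in $\bbC^2$. A function $u$ is identified with the \emph{real pair} $(u,\bar u)$. Every pair is uniquely of the form $U^1+iU^2$ with real pairs $U^1,U^2$. We define
\begin{gather*}
JU=(iU_+,-iU_-),\qquad f_3(U)=U_+U_-U,\qquad\ell(U)=\tfrac1{2i}(U_+(0)-U_-(0)),\\
\jp{U,V}=\tfrac12{\textstyle\int}(U_+V_-+U_-V_+)dy.
\end{gather*}
On real pairs these reduce to $iu$, $|u|^2u$, $\Im u(0)$, and $(u,v)_r$.

\medskip
\underline{\textit{Preliminary lemmas.}}
\begin{lemma}\label{lem:calculus}
For $k=1,2$, we have $\norm{gh}_{H^k}\lesssim\norm g_{Z^k}\norm h_{Z^k}$. For $3\leq p\leq4$, the map $f_p:Z\to Z$ is $C^1$, and its derivative is Lipschitz on bounded sets, uniformly in $p$. For $u$ in a bounded subset of $Z^k$,
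\[
\norm{(f_p-f_3)(u)}_{Z^k}+\norm{(f_p'-f_3')(u)}_{Z\to Z}\lesssim p-3.
\]
Finally, for $g\in Z^{1/2}$,
\begin{equation}\label{eq:hardy}
\norm{\jp y^{-1}g}_{L^2}\lesssim\norm g_{\cH^{1/2}}.
\end{equation}
\end{lemma}
\begin{proof}
The product estimate follows from $Z\subset L^4\cap L^\infty$ and the Leibniz rule. If $F(0)=0$, the chain rule and the description of $\dot H^{1/4}$ by differences give $\norm{F(u)}_Z\lesssim\norm F_{C^{0,1}}\norm u_Z$. On bounded sets, we deduce
\[
\norm{F(u)-F(v)}_Z\lesssim\norm F_{C^{1,1}}\norm{u-v}_Z,\qquad\norm{F(u)}_{Z^2}\lesssim\norm F_{C^2}\norm u_{Z^2}.
\]
It remains to note that $\norm{f_p}_{C^{2,1}}\lesssim1$ and $\norm{f_p-f_3}_{C^2}\lesssim p-3$ on bounded subsets of $\bbC$. For \eqref{eq:hardy}, which is also in \cite{KKP}, use $|x-y|\lesssim\jp y$ for $|x|<1$ to get
$\int_{-1}^1\int_\R\jp y^{-2}|g(y)-g(x)|^2dy\,dx\lesssim\norm g_{\dot H^{1/2}}^2$.
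\end{proof}

\underline{\textit{Linearized operator.}}
Let $L_Q=|D|+1-f_3'(Q)$. Then $L_Q(iQ)=0$ and $L_Q\Lambda Q=-Q$.

\begin{lemma}[Ground state, \cite{FL}; see also \cite{KLR}]\label{lem:Q}
The function $Q$ is strictly decreasing in $|y|$, lies in every $H^k$, and satisfies $Q+|yQ'|\lesssim\jp y^{-2}$. On even functions in $H^{1/2}$, the kernel of $L_Q$ is $\R iQ$, and $(L_Qg,g)_r\geq0$ whenever $(g,Q)_r=0$.
\end{lemma}

We record two consequences. First, since $(\Lambda Q,Q)_r=0$, there is a real even $R_1\in H^1$ with $L_Q(iR_1)=i\Lambda Q$, and
\[
e_*\coloneqq(R_1,\Lambda Q)_r>0.
\]
Second, suppose that $g$ is even, $(g,Q)_r=0$, and $(L_Qg,g)_r=0$. Then $L_Qg\in\R Q$, so $g$ is a combination of $\Lambda Q$ and $iQ$. We have $(iQ,i\Lambda^2Q)_r=-\norm{\Lambda Q}_{L^2}^2\neq0$, and the form of $L_Q$ is a compact perturbation of the squared $H^{1/2}$ norm. Hence, for all even $g\in H^{1/2}$,
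\begin{equation}\label{eq:coercive}
(L_Qg,g)_r\geq c\norm g_{H^{1/2}}^2-C\big((g,Q)_r^2+(g,\Lambda Q)_r^2+(g,i\Lambda^2Q)_r^2\big).
\end{equation}

\section{$\Lambda$-analytic space $X_\rho$}
In this section, we solve the nonlinear elliptic problem near $Q$ in a variant of the $\Lambda$-analytic spaces of \cite{KKP}. The power series norm of that paper is replaced by a supremum over a disc.

Let $Y$ be the Banach algebra of even functions (or pairs) with finite norm
\[
\norm h_Y=\norm h_{H^3}+\norm{\jp y^2h}_{L^\infty}.
\]
For real $\tau$, put $h^\tau=h(e^\tau\cdot)$. Given $0<\rho\leq1$, we say that $h\in X_\rho$ if $\tau\mapsto h^\tau$ extends from $(-\rho,\rho)$ to a bounded holomorphic map $\{|\tau|<\rho\}\to Y$. We set $\norm h_{X_\rho}=\sup_{|\tau|<\rho}\norm{h^\tau}_Y$. Since $\partial_\tau h^\tau=(yh')^\tau$, Cauchy's estimate gives
\begin{equation}\label{eq:shift}
\norm{\Lambda h}_{X_{\rho-\delta}}\leq2\delta^{-1}\norm h_{X_\rho},\qquad0<\delta<\rho.
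\end{equation}

\begin{lemma}\label{lem:B0}
The operator
\[
\cB_0(h,\mu)=\big(h-G_0f_3'(Q)h+\mu G_0JQ,\ \ell(h)\big)
\]
is invertible on $Y\times\bbC$, and on $Z^k\times\bbC$ for $k=1,2$.
\end{lemma}
\begin{proof}
The convolution kernel of $G_0$ is $\frac1\pi\int_0^\infty\frac{te^{-t}}{t^2+y^2}dt$. It is integrable and $O(y^{-2})$, so $G_0$ is bounded on $\jp y^{-2}L^\infty$. Multiplication by $Q^2$ is compact from $Y$ to $H^2\cap\jp y^{-2}L^\infty$, and from $Z^k$ to $H^{k-1}$. Thus $\cB_0$ is a compact perturbation of the identity, and it suffices to check injectivity on real pairs with real $\mu$. If $\cB_0(h,\mu)=0$, then $h\in H^1$ and $L_Qh+i\mu Q=0$. Pairing with $iQ$ gives $\mu=0$. Then $h\in\R iQ$, and $\ell(h)=0$ forces $h=0$.
\end{proof}

\begin{lemma}[Elliptic problem in $X_\rho$]\label{lem:solver}
There are $\rho^*,\delta_0,C_0>0$ such that, for $0<\rho\leq\rho^*$, $\nu\in\bbC$ with $|\nu|<\delta_0$, and $\norm g_{X_\rho}<\delta_0$, the problem
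\[
(|D|+1+\nu+\mu J)U-f_3(U)=g,\qquad\ell(U)=0
\]
has a solution $(U,\mu)=\cS(\nu,g)\in X_\rho\times\bbC$. The map $\cS$ is holomorphic, $C_0$-Lipschitz, independent of $\rho$, and real for real data. For real $\nu$, one has $\cS(\nu,0)=(\omega^{1/2}Q(\omega\cdot),0)$.
\end{lemma}
\begin{proof}
The operator
\[
(e^{-\tau}|D|+1)^{-1}=G_0\big[1+(e^{-\tau}-1)(1-G_0)\big]^{-1}
\]
is bounded on $Y$ and holomorphic near $\tau=0$. Consider the system
\[
U=(e^{-\tau}|D|+1)^{-1}\big[f_3(U)-\nu U-\mu JU+g\big],\qquad\ell(U)=0
\]
in $Y\times\bbC$. At $(U,\mu)=(Q,0)$ and $(\tau,\nu,g)=0$, its linearization is $\cB_0$. The implicit function theorem provides a holomorphic Lipschitz solution $\Sigma(\tau,\nu,g)$, unique in a fixed neighborhood of $(Q,0)$. Put $\cS(\nu,g)=\Sigma(0,\nu,g)=(U,\mu)$.

For real $\tau$, the couple $(U^\tau,\mu)$ solves the system with parameters $(\tau,\nu,g^\tau)$. By Lemma~\ref{lem:Q}, $\norm{Q^\tau-Q}_Y\to0$ as $\tau\to0$. So $(U^\tau,\mu)$ lies in the uniqueness neighborhood when $\rho^*$ and $\delta_0$ are small. Therefore $(U^\tau,\mu)=\Sigma(\tau,\nu,g^\tau)$, and the right-hand side is holomorphic for $|\tau|<\rho$. This gives the assertions in $X_\rho$. The reality and the formula for $\cS(\nu,0)$ follow from uniqueness.
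\end{proof}

From now on, $X=X_{\rho^*/8}$, and $Q_{0,\nu}$ is the first component of $\cS(\nu,0)$. By \eqref{eq:shift}, we have $\norm{\Lambda^jh}_Y\lesssim_j\norm h_X$ for every $j$.

\section{Construction of blow-up profile}\label{sec:profile}
We first build an approximate profile, and then correct it to an exact solution of \eqref{eq:intro mu}. The parameter $b>0$ is always assumed to be small.

\subsection{The almost self-similar profile}\label{sec:tail}
The next proposition is the main profile estimate of \cite{KKP}, with an additional complex frequency. We never differentiate in $b$. Hence a sharp truncation at order $1/b$ can replace the Borel integral used there.

\begin{proposition}\label{prop:Qb}
For $|\nu|<\delta_0$, there is $Q_{b,\nu}\in X$, holomorphic in $\nu$ and real for real $\nu$, such that $\ell(Q_{b,\nu})=0$ and
\begin{equation}\label{eq:Qb}
\norm{Q_{b,\nu}-Q_{0,\nu}}_X\lesssim b,\qquad\norm\Psi_X\leq\Gamma_b,
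\end{equation}
where $\Psi\coloneqq(|D|+\omega-bJ\Lambda)Q_{b,\nu}-f_3(Q_{b,\nu})$.
\end{proposition}
\begin{proof}
Let $N=\lfloor\rho^*/(16C_0b)\rfloor$ and $\rho_n=\frac{\rho^*}2-4C_0bn$, so that $\rho_N\geq\rho^*/4$. Starting from $U_0=Q_{0,\nu}$, define
\[
(U_{n+1},\mu_{n+1})=\cS(\nu,bJ\Lambda U_n),\qquad d_n=\norm{U_n-U_{n-1}}_{X_{\rho_n}}.
\]
We have $\norm{b\Lambda U_0}_{X_{\rho^*/2}}\lesssim b$, so $d_1\lesssim b$. By \eqref{eq:shift},
\[
\norm{b\Lambda(U_n-U_{n-1})}_{X_{\rho_{n+1}}}\leq\frac{d_n}{2C_0}.
\]
By induction, for $n<N$ we get $\norm{b\Lambda U_n}_{X_{\rho_{n+1}}}\lesssim b$, so that $U_{n+1}$ is defined, and $d_{n+1}\leq d_n/2$. Set $Q_{b,\nu}=U_N$. The first bound in \eqref{eq:Qb} follows, and
\[
\Psi=-\mu_NJU_N-bJ\Lambda(U_N-U_{N-1})=-\mu_NJU_N+O_X(2^{-N}).
\]
For every $U\in X$, we have the mass identity
\begin{equation}\label{eq:mass}
\jp{(|D|+\omega-bJ\Lambda)U-f_3(U),JU}=0,
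\end{equation}
because $J$ and $\Lambda$ are antisymmetric, while $|D|$ and multiplication by $U_+U_-$ are symmetric and commute with $J$. Taking $U=U_N$ gives $\mu_N\jp{U_N,U_N}=O(2^{-N})$. Since $\jp{U_N,U_N}$ is close to $M(Q)$, we conclude that $\norm\Psi_X\lesssim2^{-N}$.
\end{proof}

In what follows $|\nu|\lesssim b$. We abbreviate $Q_b=Q_{b,\nu}$, so that $\norm{Q_b-Q}_X\lesssim b$.

\subsection{Correction to an exact profile}
Let $\cT=|D|+1-bJ\Lambda$.

\begin{lemma}[Resolvent]\label{lem:G}
Let $k\in\{1,2\}$ and $g\in Z^k$. The equation $\cT h=g$ has a unique distributional solution $h=Gg\in Z^k$, and $\norm{Gg}_{Z^k}\leq4b^{-1}\norm g_{Z^k}$. Moreover,
\begin{equation}\label{eq:G-G0}
\norm{(G-G_0)g}_{Z^k}\lesssim b\min\Big\{\norm{\jp y^2g}_{H^k},\ \sum_{j\leq2}\norm{\Lambda^jg}_{H^k}\Big\}.
\end{equation}
\end{lemma}
\begin{proof}
The group $e^{-sJ\cT}$ acts by
\begin{equation}\label{eq:group}
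\widehat h_\pm(\xi)\mapsto e^{bs/2}e^{\mp i(s+|\xi|(e^{bs}-1)/b)}\widehat h_\pm(e^{bs}\xi).
\end{equation}
It multiplies the $\dot H^\theta$ norm by $e^{-b\theta s}$. So $G=J\int_0^\infty e^{-sJ\cT}ds$ is a right inverse with the stated bound. If $\cT h=0$, then $|\widehat h_\pm|$ is a multiple of $|\xi|^{-1/2}$, and $h\in Z^k$ forces $h=0$.

From $\cT G_0=1-bJ\Lambda G_0$ we obtain
\[
Gg=G_0g+bG_0J\Lambda G_0g+b^2G(J\Lambda G_0)^2g.
\]
Thus the left side of \eqref{eq:G-G0} is $\lesssim b\sum_{j=1,2}\norm{(\Lambda G_0)^jg}_{H^k}$. On the Fourier side, $\Lambda G_0$ is a first-order differential operator with bounded Lipschitz coefficients. This gives the first bound. The second follows by commuting $\Lambda$ to the right, using $[\Lambda,G_0]=G_0-G_0^2$.
\end{proof}

\begin{proposition}\label{prop:exact}
There is $\delta_1\in(0,\frac1{40})$ with the following property. Let $|\nu|<2\delta_1b$, and assume either
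\[
\text{\rm(I) } p=3\text{ and }\nu\in\bbC,\qquad\text{or}\qquad\text{\rm(II) } 3\leq p\leq3+e^{-1/b}\text{ and }\nu\in\R.
\]
Then there are $P=Q_b+h$ and $\mu=\mu_p(\nu)$ such that
\begin{equation}\label{eq:exact}
(\cT+\nu+\mu J)P=f_p(P),\qquad\norm h_{Z^2}+\norm{\Lambda h}_Z+|\mu|\leq\Gamma_b.
\end{equation}
The map $\nu\mapsto(h,\mu)\in Z\times\bbC$ is holomorphic in case {\rm(I)}. In case {\rm(II)} it is real and $C^1$, and for $|\nu|\leq\delta_1b$,
\begin{equation}\label{eq:compare}
\norm{\partial_\nu h}_Z\leq\Gamma_b,\qquad|\mu_p-\mu_3|+|\partial_\nu\mu_p-\partial_\nu\mu_3|\leq\Gamma_b\,(p-3).
\end{equation}
\end{proposition}
\begin{proof}
\textbf{Step 1.} We solve \eqref{eq:exact} with $\ell(h)=0$. Set
\[
\cB(h,\mu)=\big(h-Gf_3'(Q_b)h+\mu GJQ_b,\ \ell(h)\big).
\]
Since $yQ_b$ is bounded in $H^2$, we have $\norm{\jp y^2f_3'(Q_b)h}_{H^k}\lesssim\norm h_{Z^k}$. By \eqref{eq:G-G0}, $\cB-\cB_0=O(b)$ on $Z^k\times\bbC$ for $k=1,2$. Hence $\cB^{-1}$ is uniformly bounded. The problem becomes $(h,\mu)=\cB^{-1}(G\mathcal N,0)$, where
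\[
\mathcal N=-\Psi-(\nu+\mu J)h+\big[f_3(Q_b+h)-f_3(Q_b)-f_3'(Q_b)h\big]+(f_p-f_3)(Q_b+h).
\]
For $k=1,2$ and $\norm h_{Z^k}+|\mu|\leq\delta_1b$, Lemmas~\ref{lem:calculus} and \ref{lem:G} give
\[
\norm{G\mathcal N}_{Z^k}\leq\Gamma_b+C\delta_1(\norm h_{Z^k}+|\mu|).
\]
They also show that the Lipschitz constant of $G\mathcal N$ for $k=1$ is at most $C\delta_1+\Gamma_b$. For small $\delta_1$, we therefore have a contraction of the ball in $Z\times\bbC$. It preserves the ball in $Z^2\times\bbC$, which is a closed subset. The fixed point satisfies $\norm h_{Z^2}+|\mu|\leq\Gamma_b$. The bound on $\Lambda h$ follows from
\[
bJ\Lambda h=(|D|+\omega)h+\mu JP+\Psi-f_p(P)+f_3(Q_b).
\]
The regularity in $\nu$ follows from the uniform contraction principle.

\textbf{Step 2.} We prove \eqref{eq:compare}. Write $h_p$ for $h$. For $p=3$, Cauchy's estimate gives $\norm{\partial_\nu h_3}_Z+|\partial_\nu\mu_3|\leq\Gamma_b$. The contractions for $p$ and for $3$ differ by $O(b^{-1}(p-3))$, together with their first derivatives in $(h,\mu,\nu)$. The second derivatives of the contraction for $p=3$ are $O(b^{-1})$. Hence
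\begin{equation}\label{eq:hp-h3}
\norm{h_p-h_3}_Z+\norm{\partial_\nu(h_p-h_3)}_Z\lesssim b^{-2}(p-3),
\end{equation}
which gives the first bound. Next, pair \eqref{eq:exact} with $iQ_b$. Using $(\cT+\nu)Q_b=f_3(Q_b)+\Psi$ and \eqref{eq:mass}, we find
\[
\mu_p(P,Q_b)_r=\big((|P|^{p-1}-|Q_b|^2)h,iQ_b\big)_r-(h,i\Psi)_r.
\]
The factors $h$ and $|P|^{p-1}-|Q_b|^2$ are $O(\Gamma_b)$ in $L^\infty$, and $\Psi$ is $O(\Gamma_b)$ in $L^1$. The same holds for their $\nu$-derivatives. By \eqref{eq:hp-h3}, each of these quantities, as well as $(P,Q_b)_r=M(Q)+O(b)$ and its derivative, changes by $O(b^{-2}(p-3))$ when $p$ is replaced by $3$. Each term on the right contains two small factors, so the second bound follows.
\end{proof}

The heart of the paper is the following asymptotic formula. Its proof occupies Section~\ref{sec:stokes}.

\begin{proposition}[The multiplier]\label{prop:mu}
The constant $\kappa$ in \eqref{eq:kappa} is well-defined and positive. As $b\to0$, uniformly for complex $|\nu|<2\delta_1b$,
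\begin{equation}\label{eq:mu}
\mu_3(\nu)=\Big(\frac{\kappa^2}{M(Q)}+o(1)\Big)e^{-\frac{2\pi(1+\nu)}b}.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:profile} assuming Proposition~\ref{prop:mu}]
Given $p$ close to $3$, let $b$ be the small solution of $\kappa^2e^{-2\pi/b}=M(Q)bs_c$. Since $p-3\sim s_c$, we are in case (II). Cauchy's estimate applied to \eqref{eq:mu} gives $\partial_\nu\mu_3=-(2\pi+o(1))b^{-1}\mu_3$ for $|\nu|\leq\delta_1b$. With \eqref{eq:compare}, we get on $[-\delta_1b,\delta_1b]$
\[
\frac{\mu_p(\nu)}{bs_c}=e^{-2\pi\nu/b}+o(1),\qquad\frac{\partial_\nu\mu_p(\nu)}{s_c}=-2\pi e^{-2\pi\nu/b}+o(1).
\]
Hence there is $\nu=o(b)$ such that
\begin{equation}\label{eq:choice}
\mu_p(\nu)=bs_c,\qquad\partial_\nu\mu_p(\nu)=-(2\pi+o(1))s_c<0.
\end{equation}
For this $\nu$, equation \eqref{eq:exact} reads
\begin{equation}\label{eq:P}
|D|P+\omega P-ib\Lambda_pP=f_p(P).
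\end{equation}
Then $\omega^{-\frac1{p-1}}P(\cdot/\omega)$ solves \eqref{eq:profile} with parameter $b/\omega$, and it tends to $Q$ in $Z^2$. Since $\omega/b=1/b+o(1)$, the law \eqref{eq:law} holds for this parameter.
\end{proof}

\section{The multiplier beyond all orders}\label{sec:stokes}
In this section, we prove Proposition~\ref{prop:mu}. We work in case (I), and all estimates are uniform in $\nu$. The variable $y=x+it$ is now complex, and powers take their principal values. Define
\[
m_\pm=\frac12-\frac\mu b\pm\frac{i\omega}b,\qquad g_\pm(y)=-\frac1\pi\int_0^\infty\xi e^{iy\xi}\widehat P_\pm(\xi)\,d\xi.
\]
Then $\frac25\leq\Re m_\pm\leq\frac35$ and $\pm\Im m_\pm>0$. The functions $g_\pm$ are holomorphic for $\Im y>0$ and continuous for $\Im y\geq0$. On the real line, $|D|P_\pm=iP_\pm'-g_\pm$. So \eqref{eq:exact} becomes
\begin{equation}\label{eq:ODE}
i(1\mp by)P_\pm'\mp ibm_\pm P_\pm=F_\pm,\qquad F_\pm\coloneqq P_+P_-P_\pm+g_\pm.
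\end{equation}
Equivalently,
\begin{equation}\label{eq:ODE2}
\frac d{dy}\big[(1\mp by)^{m_\pm}P_\pm\big]=-i(1\mp by)^{m_\pm-1}F_\pm.
\end{equation}
We regard \eqref{eq:ODE} as an ODE in the upper half-plane with given source $g$. For $R_0>1$, let
\[
\Omega=\{x+it:\ x\geq0,\ t\geq0,\ x+t\geq R_0\},\qquad w(y)=|y|^{-1}(1+b|y|)^{3/5}.
\]

\begin{lemma}[Continuation]\label{lem:cont}
There is $R_0$, independent of $b$, with the following property. The restriction of $P$ to $[R_0,\infty)$ extends to a continuous pair $P^r$ on $\Omega$, which is holomorphic and solves \eqref{eq:ODE} in the interior, and
\begin{equation}\label{eq:Pr}
|P^r|\lesssim w,\qquad|F|\lesssim|y|^{-2}(1+b|y|).
\end{equation}
The restriction of $P$ to $(-\infty,-R_0]$ has an extension $P^l$ to $\{-\bar y:y\in\Omega\}$ with the same properties.
\end{lemma}
\begin{proof}
\textbf{Step 1.} We bound the source. An integration by parts gives
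\[
yg_\pm(y)=\frac i\pi\int_0^\infty e^{iy\xi}\,\widehat{xP_\pm'}(\xi)\,d\xi.
\]
The contribution of $h$ is $O(\norm{xh'}_Z)=O(\Gamma_b)$. The contribution of $Q_b$ equals $\frac1\pi\int\frac{\phi(x)}{x-y}dx$ with $\phi=xQ_b'$, and $|\phi|+|x\phi'|\lesssim\jp x^{-2}$. Let $|y|\geq1$. The region $|x-y|\geq|y|/2$ contributes $O(|y|^{-1})$. The remaining set is empty or an interval centered at $\Re y$. Subtracting $\phi(\Re y)$ there shows that it contributes $O(|y|^{-2})$. Thus
\begin{equation}\label{eq:g}
|g_\pm(y)|\lesssim w_1(y)\coloneqq|y|^{-2}(1+b|y|),\qquad|y|\geq1,\quad\Im y\geq0.
\end{equation}

\textbf{Step 2.} We integrate from the singular point $y=1/b$. For $y\in\Omega$, let $y_\tau=(1-\tau)b^{-1}+\tau y$ with $0\leq\tau\leq1$. This segment lies in the convex set $\Omega$. For bounded solutions, \eqref{eq:ODE2} integrates to
\begin{equation}\label{eq:integral}
\begin{aligned}
P_+^r(y)&=\frac ib\int_0^1\tau^{m_+-1}F_+(y_\tau)\,d\tau,\\
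P_-^r(y)&=\frac{2^{m_-}P_-(1/b)}{(1+by)^{m_-}}-i\Big(y-\frac1b\Big)\int_0^1\frac{(1+by_\tau)^{m_--1}}{(1+by)^{m_-}}F_-(y_\tau)\,d\tau.
\end{aligned}
\end{equation}
Put $r=b|y|$ and $r_\tau=1-\tau+\tau r$. In the first quadrant, $b|y_\tau|\sim r_\tau$ and $|1+by_\tau|\sim1+r_\tau\geq\tau(1+r)$. The argument of $1+by_\tau$ is nondecreasing in $\tau$, and $\Im m_-<0$. Hence
\[
\Big|\frac{(1+by_\tau)^{m_-}}{(1+by)^{m_-}}\Big|\leq\Big|\frac{1+by_\tau}{1+by}\Big|^{\Re m_-}.
\]
So both kernels in \eqref{eq:integral}, including their prefactors, are $O(b^{-1}\tau^{-3/5})$. If $|F|\leq w_1$, both integral terms are bounded by a constant times
\[
b\int_0^1\tau^{-3/5}(r_\tau^{-2}+r_\tau^{-1})\,d\tau\lesssim b(r^{-1}+r^{-2/5})\lesssim w(y).
\]
By \eqref{eq:exact}, $|P_-(1/b)|\lesssim b^2$, so the boundary term is also $O(w)$. Finally, $w^3\lesssim(R_0^{-1}+b)w_1$ on $\Omega$. Therefore, for a large constant $C_1$, then large $R_0$ and small $b$, the system \eqref{eq:integral} defines a contraction on the set of continuous pairs that are holomorphic in the interior and satisfy $|P^r|\leq C_1w$. The fixed point solves \eqref{eq:ODE} and satisfies \eqref{eq:Pr}.

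\textbf{Step 3.} On $[R_0,\infty)$, both $P$ and $P^r$ solve \eqref{eq:integral}. For $|y-1/b|\leq1$, both are $O(b)$. So on that interval $\sup|P-P^r|\lesssim b^{-1}b^2\sup|P-P^r|$, and they coincide. Away from $1/b$ the ODE is regular, so they coincide on $[R_0,\infty)$.

For $P^l$, we integrate from $-1/b$ and exchange the roles of the two components. Along the segments, $\arg(1-by)$ is nonincreasing and $\Im m_+>0$, so the same estimates hold.
\end{proof}

\begin{lemma}[The constant $\kappa$]\label{lem:kappa}
The restriction of $Q$ to $(0,\infty)$ extends to a holomorphic function $q$ on the open first quadrant, which is continuous on $\Omega$. As $b\to0$, we have $P_\pm^r(y)\to q(y)$ and $P_\pm^l(y)\to\overline{q(-\bar y)}$ locally uniformly. The limit \eqref{eq:kappa} exists and is positive.
\end{lemma}
\begin{proof}
Define $g_0$ like $g_\pm$, with $Q$ in place of $P_\pm$. It is bounded and smooth in the closed upper half-plane, and real on the imaginary axis. Also $g_\pm\to g_0$ uniformly, because $P\to Q$ in $Z^2$. On $\R$ we have $iQ'=Q^3-Q+g_0$. Since $Q$ and the Poisson kernel are even and strictly decreasing on $(0,\infty)$,
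\begin{equation}\label{eq:sign}
\Im g_0(x+it)=\partial_x(e^{-t|D|}Q)(x)<0,\qquad x,t>0.
\end{equation}

\textbf{Step 1.} For each $x>0$, let $t\mapsto q(x+it)$ be the maximal solution of
\begin{equation}\label{eq:q}
\partial_tq=q^3-q+g_0(x+it),\qquad q(x)=Q(x).
\end{equation}
Write $q=q_1-iq_2$ with $q_1,q_2$ real. Then
\begin{equation}\label{eq:q2}
\partial_tq_2=(3q_1^2-q_2^2-1)q_2-\Im g_0,
\end{equation}
so $q_2>0$ for $t>0$ by \eqref{eq:sign}. Suppose that $|q|\to\infty$ as $t\uparrow t_*<\infty$. Then $\partial_t(q^{-2})\to-2$, so $2(t_*-t)q^2\to1$. Hence $2(t_*-t)q_1^2\to1$ and $(t_*-t)q_2^2\to0$. Now \eqref{eq:q2} gives $\partial_t\log q_2\geq(t_*-t)^{-1}$ near $t_*$. Thus $q_2\gtrsim(t_*-t)^{-1}$, a contradiction.

So $q$ is defined on the whole quadrant. The function $\phi=\partial_tq-i\partial_xq$ solves $\partial_t\phi=(3q^2-1)\phi$ and vanishes at $t=0$. Hence $q$ is holomorphic.

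\textbf{Step 2.} By \eqref{eq:ODE} and \eqref{eq:Pr}, the functions $P_\pm^r$ are bounded and equicontinuous on compact subsets of $\Omega$ as $b\to0$. Any limit is holomorphic in the interior and equals $Q$ on $[R_0,\infty)$, so it coincides with $q$. The same argument applies to $P^l_\pm$. In particular, $q$ extends continuously to $\Omega$, satisfies $|q|\lesssim|y|^{-1}$ there, and solves the ODE in \eqref{eq:q} for $x=0$ and $t\geq R_0$. On this half-line, \eqref{eq:q2} reads
\[
\partial_tq_2=(-1+O(t^{-2}))q_2,\qquad q_2\geq0.
\]
Therefore $\kappa=2\lim_{t\to\infty}e^tq_2(it)$ exists. It is positive unless $q_2(it)=0$ for all $t\geq R_0$.

\textbf{Step 3.} Suppose that $q(it)$ is real for $t\geq R_0$. For $x=0$, the ODE in \eqref{eq:q} is real, and its cubic term is dissipative for decreasing $t$. So the real solution $q(it)$ extends down to $t=0$. By continuous dependence on $x$ and on the value at $t=R_0$, the functions $q(x+it)$ converge to this solution as $x\downarrow0$, uniformly for $0\leq t\leq R_0$. Thus $q$ is continuous on the closed quadrant and real on the imaginary axis, and $q(0)=Q(0)>0$. By the ODE, $q'$ is also continuous up to the axis.

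Now $q_2$ vanishes on the axis and is positive to its right. The Cauchy--Riemann equations give $\partial_tq_1=\partial_xq_2\geq0$ on the axis. Hence $q(it)\geq Q(0)$ for all $t$. This contradicts $|q(it)|\lesssim t^{-1}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:mu}]
\textbf{Step 1.} We define the tail coefficients. For $y\in\Omega$ with $|y|\geq2/b$, equation \eqref{eq:ODE} gives
\[
\frac d{dy}\big[(y\mp b^{-1})^{m_\pm}P_\pm^r\big]=\pm ib^{-1}(y\mp b^{-1})^{m_\pm-1}F_\pm=O_b(|y|^{\Re m_\pm-2}).
\]
On the real axis, the last constant is independent of $b$. Integrating along this axis and along circular arcs, we find $c_\pm\in\bbC$ such that $y^{m_\pm}P_\pm^r(y)\to c_\pm$ as $y\to\infty$ in $\Omega$, and
\begin{equation}\label{eq:tail}
P_\pm(y)=c_\pm(y\mp b^{-1})^{-m_\pm}+O(y^{-1}),\qquad y\geq2/b.
\end{equation}
In the same way, $(-y)^{m_\pm}P_\pm^l(y)$ has a limit at infinity. It equals $c_\pm$ because $P$ is even.

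\textbf{Step 2.} We compute $c_+c_-$ from the jump across the imaginary axis. For $t\geq R_0$, put
\[
k_\pm(t)=(1\mp ibt)^{m_\pm}\big(P_\pm^r(it)-P_\pm^l(it)\big).
\]
By Step 1, $t^{m_\pm}(P_\pm^r-P_\pm^l)(it)\to(e^{-i\pi m_\pm/2}-e^{i\pi m_\pm/2})c_\pm$. Hence
\begin{equation}\label{eq:k infty}
k_+(\infty)=b^{m_+}(e^{-i\pi m_+}-1)c_+,\qquad k_-(\infty)=b^{m_-}(1-e^{i\pi m_-})c_-.
\end{equation}
On the other hand, $P^r$ and $P^l$ solve \eqref{eq:ODE2} with the same source $g$. So
\[
k_\pm'=(1\mp ibt)^{m_\pm-1}\big(f_3(P^r)-f_3(P^l)\big)_\pm.
\]
We have $|\Re(m_+-m_-)|\leq\frac15$ and $|\Im(m_++m_-)|\leq\Gamma_b$. So the moduli of $(1-ibt)^{m_+}$ and $(1+ibt)^{m_-}$ agree up to a factor $C(1+bt)^{1/5}$. With \eqref{eq:Pr}, this gives
\[
|k'|\lesssim(1+bt)^{-4/5}w^2|k|=t^{-2}(1+bt)^{2/5}|k|.
\]
By Gronwall's inequality, $|k(\infty)-k(R)|\lesssim(R^{-1}+b)|k(R)|$ for $R\geq R_0$. For fixed $R$, Lemma~\ref{lem:kappa} gives $k_\pm(R)\to2ie^R\Im q(iR)$ as $b\to0$. Letting $b\to0$ and then $R\to\infty$, we obtain $k_\pm(\infty)=-i\kappa+o(1)$. Since $m_+-m_-=2i\omega/b$ and $m_++m_-=1+O(\Gamma_b)$, formula \eqref{eq:k infty} yields
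\begin{equation}\label{eq:c}
|c_\pm|\sim b^{-\Re m_\pm}e^{-\pi/b},\qquad bc_+c_-=(\kappa^2+o(1))e^{-2\pi\omega/b}.
\end{equation}

\textbf{Step 3.} We use the balance of mass. Multiply the two components of \eqref{eq:exact} by $P_-$ and $P_+$, respectively, and subtract:
\[
P_-|D|P_+-P_+|D|P_-+2i\mu P_+P_--ib(yP_+P_-)'=0.
\]
For real $|y|\geq R_0$, we have $|P|\lesssim|y|^{-2/5}$ by \eqref{eq:Pr}, and $||D|P|\leq|P'|+|g|\lesssim|y|^{-1}$ by \eqref{eq:exact} and \eqref{eq:g}. In particular, $P\in L^4$ and $|D|P\in L^{4/3}$. By the symmetry of $|D|$, the function $P_-|D|P_+-P_+|D|P_-$ has integral zero over $\R$. Therefore
\begin{equation}\label{eq:flux}
\mu\int_{-R}^RP_+P_-\,dy=bRP_+(R)P_-(R)+O(R^{-2/5}).
\end{equation}
Choose $R=e^{30/b}$, so that $R^{-2/5}=e^{-12/b}=o(e^{-2\pi/b})$. The a priori bound $|\mu|\leq\Gamma_b$ gives $R^{2\mu/b}\to1$. By \eqref{eq:tail} and \eqref{eq:c}, we have $P_\pm(R)=(1+o(1))c_\pm R^{-m_\pm}$. So the right side of \eqref{eq:flux} equals $(1+o(1))bc_+c_-$.

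On the left, the integral over $|y|\leq2/b$ tends to $M(Q)$ by \eqref{eq:exact}. By \eqref{eq:tail} and \eqref{eq:c}, the rest of the integral is
\[
O\big(|c_+c_-|\log R+|c_+|+|c_-|+b\big)=o(1).
\]
Thus $\mu M(Q)=(1+o(1))bc_+c_-$, and \eqref{eq:mu} follows from \eqref{eq:c}.
\end{proof}

\section{Modulation analysis}
This section contains the proof of Theorem~\ref{thm:blowup}. Let $b,\nu,P$ be as in \eqref{eq:choice} and \eqref{eq:P}. From now on all pairs are real, and we view them as functions. We renormalize by
\begin{equation}\label{eq:renorm}
u(t,x)=\lambda^{-\frac1{p-1}}e^{i\omega s}(P+\epsilon(s))\Big(\frac x\lambda\Big),\qquad\lambda=1-bt=e^{-bs}.
\end{equation}
Then \eqref{eq:HW} becomes
\begin{equation}\label{eq:eps}
\partial_s\epsilon=\cL\epsilon+N(\epsilon),\qquad\cL=\cL_0+i\cV,\qquad\cL_0=-i(|D|+\omega)-b\Lambda_p.
\end{equation}
Here $\cV\epsilon=f_p'(P)\epsilon=V_1\epsilon+V_2\bar\epsilon$, where $V_1,V_2\in H^1$ and $V_1$ is real. By Lemma~\ref{lem:calculus}, $N(0)=0$ and, on the unit ball of $Z$,
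\begin{equation}\label{eq:N}
\norm{N(\epsilon)-N(\tilde\epsilon)}_Z\lesssim(\norm\epsilon_Z+\norm{\tilde\epsilon}_Z)\norm{\epsilon-\tilde\epsilon}_Z.
\end{equation}
By the proof of Lemma~\ref{lem:G}, the $\R$-linear operator $\cL$ generates a strongly continuous group on $Z$, with domain $\{h\in Z:\cL h\in Z\}$.

\begin{lemma}[Decomposition]\label{lem:decomp}
There is a splitting $Z=\Zu\oplus\Zs$ into closed real subspaces, invariant under $e^{s\cL}$, with the following properties. The space $\Zu$ is finite-dimensional and lies in the domain of $\cL$. All eigenvalues of $\cL|_{\Zu}$ have nonnegative real part. For some $a>0$, one has $\norm{e^{s\cL}|_{\Zs}}\lesssim_pe^{-2as}$ for $s\geq0$.
\end{lemma}

The proof is given in Appendix~\ref{sec:decomp}. We now identify $\Zu$. Set
\[
e_1=iP,\qquad e_2=\Lambda_pP,\qquad e_3=\frac{e_2-\omega\partial_\nu P}b,\qquad\sigma=-\frac{\omega\,\partial_\nu\mu_p}b.
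\]
These vectors lie in $Z$ by Proposition~\ref{prop:exact}, and $0<\sigma\leq\Gamma_b$ by \eqref{eq:choice}. We multiply \eqref{eq:P} by $i$, apply $\Lambda_p+1$ to \eqref{eq:P}, and differentiate \eqref{eq:exact} in $\nu$. This gives
\begin{equation}\label{eq:e}
\cL e_1=0,\qquad\cL e_2=\omega e_1+be_2,\qquad\cL e_3=e_2-\sigma P.
\end{equation}
The span of $e_1,e_2$ is invariant, with eigenvalues $0$ and $b$. Hence it is contained in $\Zu$.

\begin{proposition}[Mode stability]\label{prop:mode}
For $p$ close to $3$, $\Zu=\operatorname{span}_\R\{e_1,e_2\}$.
\end{proposition}
\begin{proof}
Write $\norm\cdot_*=\norm\cdot_{Z^{1/2}}$.

\textbf{Step 1.} We compare $\cL$ with the linearization at $Q_b$. Let $\cV_b=f_3'(Q_b)$ and $\cA=|D|+\omega-\cV_b-ib\Lambda$. The coefficients satisfy
\begin{align*}
|\cV-\cV_b|&\lesssim(|P|+|Q_b|)|h|+(p-3)|Q_b|,\\
|y\partial_y(\cV-\cV_b)|&\lesssim|P||yh'|+(|h|+p-3)|yQ_b'|.
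\end{align*}
Hence, by \eqref{eq:exact},
\begin{equation}\label{eq:V}
\norm{\cV-\cV_b}_{L^2}+\norm{y\partial_y(\cV-\cV_b)}_{L^2}\leq\Gamma_b.
\end{equation}
By Proposition~\ref{prop:Qb}, the following identities hold up to errors $O_Y(\Gamma_b)$:
\begin{equation}\label{eq:A}
\cA(iQ_b)=0,\qquad\cA\Lambda Q_b=-\omega Q_b+ib\Lambda Q_b,\qquad\cA\partial_\nu Q_b=-Q_b.
\end{equation}
The operator $\cA$ is symmetric, and $\cL=-i\cA+bs_c+i(\cV-\cV_b)$. So, for $g$ in the domain of $\cL$,
\begin{equation}\label{eq:pairings}
\begin{aligned}
(\cL g,Q_b)_r&=O(\Gamma_b\norm g_*),\\
(\cL g,i\Lambda Q_b)_r&=\omega(g,Q_b)_r-b(g,i\Lambda Q_b)_r+O(\Gamma_b\norm g_*).
\end{aligned}
\end{equation}
The pairings of $\cL g$ with $\Lambda Q_b$ and $i\Lambda^2Q_b$ are $O(\norm g_*)$.

Up to errors $O_Z(\Gamma_b)$, the vectors $e_1,e_2,e_3$ equal $iQ_b$, $\Lambda Q_b$, and $r_b\coloneqq b^{-1}(\Lambda-\omega\partial_\nu)Q_b$. Since $(\Lambda-\omega\partial_\nu)Q_{0,\nu}=0$, the bound \eqref{eq:Qb} and Cauchy's estimate show that $r_b$ and $\Lambda r_b$ are bounded in $Y$. Then \eqref{eq:A} gives $L_Qr_b=i\Lambda Q+O_{L^2}(b)$. Pairing with $iR_1$ yields the first relation below. The second follows from \eqref{eq:e} and \eqref{eq:pairings} with $g=e_3$:
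\begin{equation}\label{eq:beta}
(e_3,i\Lambda Q_b)_r=e_*+O(b),\qquad\beta\coloneqq(e_3,Q_b)_r=(e_*+O(b))\,b.
\end{equation}

\textbf{Step 2.} We derive modulation equations. Let $\epsilon(s)$ solve $\partial_s\epsilon=\cL\epsilon$ in $\Zu$. Using the orthogonality conditions of \cite{KKP}, which go back to Merle and Rapha\"el \cite{MR}, we decompose
\begin{equation}\label{eq:ortho}
\epsilon=\eta+\theta_1e_1+\theta_2e_2+\theta e_3,\qquad(\eta,i\Lambda^2Q_b)_r=(\eta,\Lambda Q_b)_r=(\eta,i\Lambda Q_b)_r=0.
\end{equation}
Up to $O(b)$, the matrix pairing $e_1,e_2,e_3$ with these three directions is bounded and triangular, with diagonal $(-\norm{\Lambda Q}_{L^2}^2,\norm{\Lambda Q}_{L^2}^2,e_*)$. So it has a uniformly bounded inverse. The function $\eta$ is smooth in $s$ with values in the domain of $\cL$. By \eqref{eq:e},
\begin{equation}\label{eq:eta}
\eta_s=\cL\eta-a_1e_1-a_2e_2-\theta_se_3-\sigma\theta P
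\end{equation}
for some real functions $a_1,a_2$. Differentiating the orthogonality conditions gives
\begin{equation}\label{eq:a}
|a_1|+|a_2|\lesssim\norm\eta_*+\sigma|\theta|.
\end{equation}
Put $n=(\eta,Q_b)_r$ and $m=n+\beta\theta$. The pairings of $e_1,e_2$ with $Q_b$ and $i\Lambda Q_b$ are $O(\Gamma_b)$. So pairing \eqref{eq:eta} with $i\Lambda Q_b$ and with $Q_b$, and using \eqref{eq:pairings}, gives
\begin{align}
(e_*+O(b))\theta_s&=\omega n+O(\Gamma_b\norm\eta_*+\sigma|\theta|),\label{eq:theta}\\
m_s&=-(M(Q)+O(b))\sigma\theta+O(\Gamma_b\norm\eta_*).\notag
\end{align}
Now insert $\sigma\theta=\sigma m/\beta+O(\Gamma_b\norm\eta_*)$ and $n_s=m_s-\beta\theta_s$. By \eqref{eq:beta},
\begin{align*}
m_s&=-(M(Q)+O(b))\sigma\beta^{-1}m+O(\Gamma_b\norm\eta_*),\\
n_s&=-(1+O(b))bn+O(\Gamma_b\norm\eta_*+b^{-1}\sigma|m|).
\end{align*}
Since $\sigma>0$ and $\beta>0$, Young's inequality yields
\begin{equation}\label{eq:mn}
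(\sigma m^2)_s\leq-\sigma^2m^2+\Gamma_b\norm\eta_*^2,\qquad(n^2)_s\leq-bn^2+b^{-4}\sigma^2m^2+\Gamma_b\norm\eta_*^2.
\end{equation}

\textbf{Step 3.} We define an energy for $\eta$. Since $\eta$ need not lie in $L^2$, we truncate the mass at low frequencies. Let $\chi(\xi)=\min\{1,b^{-4}|\xi|^{1/2}\}$, which equals $1$ for $|\xi|\geq b^8$. Define
\begin{align*}
\cE(g,\tilde g)&=\frac1{2\pi}\Re\int(|\xi|+\omega\chi)\,\widehat g\,\overline{\widehat{\tilde g}}\,d\xi-(\cV g,\tilde g)_r,\\
\cD_0&=\frac1{2\pi}\int_{|\xi|<b^8}\chi|\widehat\eta|^2d\xi,\qquad\cD=\norm\eta_{\dot H^{1/2}}^2+\cD_0.
\end{align*}
From the definition of $\chi$ and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:low}
|\cE(g,\tilde g)|\lesssim b^{-4}\norm g_*\norm{\tilde g}_*,\qquad\norm\eta_*\lesssim b^{-2}\cD^{1/2},\qquad\int_{|\xi|<b^8}|\widehat\eta|\,d\xi\lesssim b^4\cD_0^{1/2}.
\end{equation}
Let $\tilde\eta=\chi(D)^{1/2}\eta$. Then $\norm\eta_*^2+\cD\lesssim\norm{\tilde\eta}_{H^{1/2}}^2$ and $\norm{\eta-\tilde\eta}_{L^\infty}\lesssim b^4\norm{\tilde\eta}_{L^2}$. With \eqref{eq:V}, this gives
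\[
\cE(\eta,\eta)\geq(L_Q\tilde\eta,\tilde\eta)_r-Cb\norm{\tilde\eta}_{H^{1/2}}^2.
\]
By \eqref{eq:ortho}, the pairings of $\tilde\eta$ with $Q,\Lambda Q,i\Lambda^2Q$ equal $n,0,0$ up to $O(b\norm{\tilde\eta}_{H^{1/2}})$. So \eqref{eq:coercive} implies
\begin{equation}\label{eq:E lower}
\cE(\eta,\eta)\geq c\cD-Cn^2.
\end{equation}

\textbf{Step 4.} We compute the dissipation. Let $A(\xi)=|\xi|+\omega\chi(\xi)$. Differentiating the explicit free flow \eqref{eq:group} at $s=0$ gives
\[
\Re\int A\,\widehat\eta\,\overline{\widehat{\cL_0\eta}}\,d\xi=-\frac b2\int(\xi A'-2s_cA)|\widehat\eta|^2d\xi.
\]
Since $\eta$ is in the domain of $\cL$, we have $\Lambda\eta\in L^2+L^4$. Also $\cV\eta\in L^2\cap L^{4/3}$. So we may integrate by parts to get $(\cV\eta,\Lambda\eta)_r=-\frac12((y\partial_y\cV)\eta,\eta)_r$. Collecting terms,
\begin{align*}
\cE(\eta,\cL\eta)={}&-\frac b2\Big[\norm\eta_{\dot H^{1/2}}^2+((y\partial_y\cV)\eta,\eta)_r+\frac\omega2\cD_0\Big]\\
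&+bs_c\cE(\eta,\eta)+\omega\big(\cV\eta,i(1-\chi(D))\eta\big)_r.
\end{align*}
The second line is $O(b^2\cD)$ by \eqref{eq:V} and \eqref{eq:low}. The first two terms in the bracket add up to $\mathbf H(\eta)+O(b\norm\eta_{\cH^{1/2}}^2+\Gamma_b\cD)$. By \eqref{eq:ortho} and \eqref{eq:hardy}, the four pairings in Proposition~\ref{prop:spectral} equal $n,0,0,0$ up to $O(b\norm\eta_{\cH^{1/2}})$. That proposition extends to $Z^{1/2}$ by density. Therefore
\[
\cE(\eta,\cL\eta)\leq-cb\cD+Cn^2.
\]

It remains to treat the other terms of \eqref{eq:eta}. By \eqref{eq:A}, up to $O_Y(\Gamma_b)$, the operator $|D|+\omega-\cV_b$ maps
\[
iQ_b\mapsto-b\Lambda Q_b,\qquad\Lambda Q_b\mapsto-\omega Q_b+ib\Lambda Q_b+ib\Lambda^2Q_b.
\]
Hence \eqref{eq:ortho}, \eqref{eq:V}, and \eqref{eq:low} give
\[
|\cE(\eta,e_1)|+|\cE(\eta,e_2)|\lesssim b^4\cD^{1/2}+|n|,\qquad|\cE(\eta,e_3)|+|\cE(\eta,P)|\lesssim b^{-6}\cD^{1/2}.
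\]
By \eqref{eq:a} and \eqref{eq:theta}, the corresponding coefficients satisfy
\[
|a_1|+|a_2|\lesssim b^{-2}\cD^{1/2}+b^{-1}\sigma|m|,\qquad|\theta_s|+\sigma|\theta|\lesssim|n|+b^{-1}\sigma|m|+\Gamma_b\cD^{1/2}.
\]
Young's inequality now gives
\begin{equation}\label{eq:E decay}
\frac d{ds}\cE(\eta,\eta)\leq-cb\cD+b^{-16}(n^2+\sigma^2m^2).
\end{equation}

\textbf{Step 5.} Let
\[
\mathcal F=\cE(\eta,\eta)+b^{-17}n^2+b^{-22}\sigma m^2.
\]
By \eqref{eq:low} and \eqref{eq:E lower}, $\mathcal F\sim_p\cD+m^2$. By \eqref{eq:mn} and \eqref{eq:E decay},
\[
\mathcal F_s\leq-cb\cD-\sigma^2m^2.
\]
So $\mathcal F$ decays exponentially. It vanishes only when $\eta=0$ and $\theta=0$. Thus it defines a positive definite quadratic form on $\Zu/\operatorname{span}\{e_1,e_2\}$, and the flow induced on this quotient decays exponentially. But all its eigenvalues have nonnegative real part. Hence the quotient is trivial.
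\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:blowup}]
Constants may now depend on $p$. Let $\Pi$ be the projection onto $\Zu$ along $\Zs$. For small $z\in\Zs$, consider the Lyapunov--Perron equation
\[
\epsilon(s)=e^{s\cL}z+\int_0^se^{(s-s')\cL}(1-\Pi)N(\epsilon(s'))\,ds'-\int_s^\infty e^{(s-s')\cL}\Pi N(\epsilon(s'))\,ds'.
\]
The norm of $e^{-s\cL}\Pi$ grows at most polynomially for $s\geq0$. By \eqref{eq:N} and Lemma~\ref{lem:decomp}, the right side is a contraction on a small ball for the norm $\sup_{s\geq0}e^{as}\norm{\epsilon(s)}_Z$. The fixed point solves \eqref{eq:eps} and satisfies $\norm{\epsilon(s)}_Z\lesssim e^{-as}\norm z_Z$. Its initial value is $z+\Phi(z)$, where $\Phi$ is Lipschitz with values in $\Zu$ and $\norm{\Phi(z)}_Z\lesssim\norm z_Z^2$. For $u_0$ near $P$, define
\[
\Xi(u_0)=\Pi(u_0-P)-\Phi\big((1-\Pi)(u_0-P)\big)\in\Zu.
\]

If $\Xi(u_0)=0$, then \eqref{eq:renorm} gives a solution $u\in C([0,1/b);Z)$ of \eqref{eq:HW} with datum $u_0$. Since $f_p(u)$ is locally bounded in $H^1$, Duhamel's formula shows that $u\in C([0,1/b);H^1)$ if $u_0\in H^1$. After the rescaling by $\omega$ in the proof of Theorem~\ref{thm:profile}, formula \eqref{eq:renorm} becomes \eqref{eq:blowup} with $\alpha=a/b$. The form \eqref{eq:blowup} is preserved by scaling and phase rotation. It remains to find zeros of $\Xi$.

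(1) By density, there is a real space $W$ of even test functions such that $\Pi:W\to\Zu$ is an isomorphism. Let $\varphi$ be an even test function close to $P$ in $Z$. For small $\psi\in W$,
\[
\Xi(\varphi+\psi)=\Pi\psi+O(\norm{\varphi-P}_Z+\norm\psi_Z^2).
\]
By Brouwer's theorem, this vanishes for some small $\psi$. We take $u_0=\varphi+\psi$.

(2) Since $\Lambda_pP\in Z$, Proposition~\ref{prop:mode} gives
\[
\Xi\big(e^{i\gamma+\frac\tau{p-1}}u_0(e^\tau\cdot)\big)=\gamma e_1+\tau e_2+o(|\gamma|+|\tau|)+O(\norm{u_0-P}_Z).
\]
The left side is continuous in $(\gamma,\tau)$, with values in $\operatorname{span}\{e_1,e_2\}$. By Brouwer's theorem, it has a zero whenever $\norm{u_0-P}_Z$ is small. Undoing the symmetries gives \eqref{eq:blowup}. Finally, the even functions in $H^1$ embed continuously and densely in $Z$. So the set of such data is open and nonempty.
\end{proof}

\appendix
\section{Decomposition of the linearized flow}\label{sec:decomp}
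The half-wave flow has no local smoothing, so compactness does not follow directly from the decay of $\cV$. The term $V_2\bar\epsilon$ is instead non-resonant at high frequency, and we remove it by a normal form.

\begin{proof}[Proof of Lemma~\ref{lem:decomp}]
Let $a_0=b(\frac14-s_c)>0$. Take a weakly null sequence $\epsilon_n(0)$ in the unit ball of $Z$, and set $\epsilon_n(s)=e^{s\cL}\epsilon_n(0)$. We claim that
\begin{equation}\label{eq:ess}
\limsup_{n\to\infty}\norm{\epsilon_n(1)}_Z\leq e^{-a_0}.
\end{equation}
The functions $\epsilon_n(s)$ are bounded in $Z$ for $0\leq s\leq1$, and weakly null for each $s$. Since $\norm{e^{s\cL_0}}\leq e^{-a_0s}$,
\[
e^{2a_0}\norm{\epsilon_n(1)}_Z^2\leq1+2\int_0^1e^{2a_0s}\Re(i\cV\epsilon_n,\epsilon_n)_Z\,ds.
\]
For each $s$, $\epsilon_n$ tends to zero pointwise and boundedly. So $V_j\epsilon_n\to0$ and $V_j'\epsilon_n\to0$ in $L^2$, and by interpolation $\cV\epsilon_n\to0$ in $\dot H^{1/4}$. Put $\zeta_n=\partial_y\epsilon_n$. Since $V_1$ is real,
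\[
\Re(i\cV\epsilon_n,\epsilon_n)_Z=\Im\int\overline{V_2}\,\zeta_n^2\,dy+o(1).
\]
We may approximate $\overline{V_2}$ uniformly by test functions. So \eqref{eq:ess} follows once we show that
\begin{equation}\label{eq:osc}
\int_0^1e^{2a_0s}\int V\zeta_n^2\,dy\,ds\to0\qquad\text{for every }V\in C_c^\infty(\R).
\end{equation}

We have $\partial_s\zeta_n=-i(|D|+1)\zeta_n-b\Lambda\zeta_n+r_n$, with $r_n$ bounded in $L^2$. Hence
\begin{align*}
\frac d{ds}\int\zeta_nVG_0\zeta_n\,dy={}&-2i\int V\zeta_n^2\,dy+\int r_n(VG_0+G_0V)\zeta_n\,dy\\
&+\int\zeta_n\big(b[\Lambda,VG_0]-i[|D|,V]G_0\big)\zeta_n\,dy.
\end{align*}
This is first checked for smooth data and source, and its integrated form extends by density. The operators $VG_0$, $G_0V$, and $[\Lambda,VG_0]=yV'G_0+V|D|G_0^2$ are compact on $L^2$. So is $[|D|,V]G_0$, since its Fourier kernel is bounded by a constant times $|\xi-\xi'||\widehat V(\xi-\xi')|/(1+|\xi'|)$, which is square integrable. As $\zeta_n(s)\rightharpoonup0$, the last two integrals and $\int\zeta_nVG_0\zeta_n\,dy$ tend to zero, boundedly in $s$. Multiplying by $e^{2a_0s}$ and integrating gives \eqref{eq:osc}.

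Since $Z$ is a separable Hilbert space, \eqref{eq:ess} shows that the distance from $e^{\cL}$ to the compact operators is at most $e^{-a_0}<1$. Thus the semigroup is quasi-compact. For such a semigroup, the spectrum of the generator in the closed right half-plane consists of finitely many eigenvalues of finite algebraic multiplicity, and the semigroup decays exponentially on the complementary spectral subspace \cite[Theorem~V.3.7]{EN}. We apply this to the complexification of $\cL$. The spectral projection commutes with conjugation, so it restricts to the real space $Z$.
\end{proof}

\end{document}
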